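\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\GG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diml}{\dim_\Lambda}
\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}\medskip}
\newcommand{\stat}[1]{\medskip\par{\bf #1}\ }
\newcommand{\pf}{\medskip\par\noindent{\it Proof.}\ }
\newcommand{\pfend}{\hskip.5cm QED\medskip\par}

\begin{document}

\begin{center}
{\bf\Large Multiplier ideals, complex tori and

\vskip.2cm
Gaussian Gabor frames on arbitrary lattices}
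\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\footnotetext{{\it Key words and phrases:} Gabor frame, Fock space, complex torus, multiplier ideal}
\footnotetext{{\it 2020 Mathematics Subject Classification:} Primary 42C15; Secondary 32A36, 32J27, 14F18.}

\bigskip
{\bf Abstract.} We give a density criterion for Gaussian Gabor frames which applies to every lattice $\Gamma\subset\CC^n$:

--- the Gaussian generates a frame over $\Gamma$ if, for all $b\geq1$, each discrete orthogonal projection of $\Gamma$ to a complex subspace of dimension $b$ has covolume less than $b!/b^b$

--- since covolume at most $1$ is necessary, this decides which dilates of a given lattice carry a frame, up to a factor $\sqrt e$ that does not depend on the dimension.

\head{Introduction}

Let $\Gamma$ be a lattice in $\RR^{2n}=\CC^n$. A basic problem of time-frequency analysis is to decide when the functions
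$$y\mapsto e^{2\pi i\xi\cdot y}e^{-\pi|y-x|^2},\qquad (x,\xi)\in\Gamma,$$
form a frame of $L^2(\RR^n)$, or equivalently when $\Gamma$ is a set of sampling for the Fock space. For $n=1$, Lyubarskii \cite{Ly}, Seip and Wallst\'en \cite{S}, \cite{SW} showed that this happens exactly when the covolume $|\Gamma|$ is less than $1$. For $n\geq2$ the inequality $|\Gamma|\leq1$ remains necessary \cite{Li}. But no bound on the covolume is sufficient, as one sees from the product of a very dense lattice and a sparse one. The problem has therefore been to find density conditions that are sufficient.

Gr\"ochenig \cite{G} and Gr\"ochenig and Lyubarskii \cite{GL} obtained such conditions for special lattices, by reduction to one variable. The closest earlier work is that of Luef and Wang \cite{LW}. They consider the complex torus $\CC^n/\Gamma^\circ$, where $\Gamma^\circ$ is the symplectic dual of $\Gamma$, and prove that $|\Gamma|<n!/n^n$ suffices if this torus has no proper analytic subvarieties of positive dimension. That hypothesis holds for almost all lattices, but for $n\geq2$ it fails on a dense set, which contains every lattice with rational coordinates. For an arbitrary lattice they give a criterion by means of a Seshadri constant, which involves all subvarieties of the torus. Already for the square lattice this criterion misses the critical dilation by a factor $\sqrt n$.

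Here we remove the hypothesis on subvarieties, and show that only subtori need to be examined. We prove that the Gaussian generates a frame over $\Gamma$ whenever
$$|\pr_W\Gamma|<\frac{b!}{b^b},\qquad b=\dim W,$$
for every nonzero complex subspace $W$ such that the orthogonal projection $\pr_W\Gamma$ is discrete (theorem 4.3). The same inequalities with ``$\leq1$'' on the right are necessary. As $b!/b^b>e^{-b}$, the necessary and the sufficient condition differ by a dilation of ratio at most $\sqrt e$, for every lattice in every dimension. There is a similar statement for a Gaussian multiplied by a polynomial. We do not obtain an exact description of the lattices that carry a frame. Our constant is optimal for $n\leq2$, and the ratio $\sqrt e$ cannot be replaced by any number less than $\sqrt2$ (remark 4.6).

The criterion has the same shape as the estimate of Kannan and Lov\'asz for covering radii \cite{KL}, see also \cite{F}. When the symplectic form is integral on $\Gamma^\circ$, the torus is a polarized abelian variety, and our inequalities are the ones proposed by Ito for base point freeness. That algebraic question was answered in dimension at most three by Ito \cite{I}, and up to a factor $2^b$ by Jiang \cite{J}. Our proof covers these lattices too. For an arbitrary lattice, however, there is no line bundle to work with. Nor can one pass to the limit from polarized tori, because the frame property is not preserved under limits.

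We work instead with closed invariant subspaces of Fock spaces, measured by their von Neumann dimension. Translations of the torus permute these subspaces and preserve dimensions. We use this to show that a suitable vanishing order is maximized along a subtorus, and we construct a singular weight whose multiplier ideal is cosupported there.

Several ingredients come from elsewhere. The quantity that we maximize is an analogue of the one defining the stability threshold of Fujita and Odaka \cite{FO} and Blum and Jonsson \cite{BJ}. Optimization in a fixed degree, with attainment deduced from semicontinuity of thresholds, is used in the proof of Fujita's freeness conjecture \cite{O}. The idea of intersecting optimal centres is due to Zhuang \cite{Z}, and lemma 1.4 is a form of an inequality of Xu and Zhuang \cite{XZ}. The final $\bar\partial$ argument follows \cite{BO} and \cite{LW}.

\head{0. Notation and conventions}

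$\langle z,w\rangle$\quad the standard hermitian form on $\CC^n$, linear in $z$

$dV$\quad Lebesgue measure

$|\Lambda|$\quad covolume of a lattice $\Lambda$ in its real span

$\Gamma^\circ$\quad the lattice $\{\lambda\ |\ \im\langle\lambda,\gamma\rangle\in\ZZ\text{ for all }\gamma\in\Gamma\}$

$\pr_W$\quad orthogonal projection onto $W$

$F_t$\quad the Hilbert space of entire $f$ with $\int|f|^2e^{-\pi t|z|^2}dV<\infty$, for $t>0$

$k_w(z)=t^ne^{\pi t\langle z,w\rangle}$\quad the reproducing kernel of $F_t$

$\tau_af(z)=e^{\pi t\langle z,a\rangle-\pi t|a|^2/2}f(z-a)$\quad the unitary translations of $F_t$

$I_Z$, $\fm_x$\quad the ideal sheaves of an analytic set and of a point

$V(\fa)$\quad the zero set of $\fa$

$|\fa|^2$\quad the sum of the squared moduli of local generators of $\fa$

\medskip
Throughout, $\Lambda\subset\CC^n$ is a lattice of rank $2n$ and $X=\CC^n/\Lambda$. We do not assume that $X$ is algebraic. A {\it $\Lambda$-subspace} is a complex subspace $W$ spanned over $\RR$ by $\Lambda\cap W$. These subspaces correspond to the subtori of $X$. An {\it ideal} is a nonzero coherent ideal sheaf on $X$, and we use the same letter for its pull-back to $\CC^n$. The operator $\tau_a\tau_b$ is a unimodular multiple of $\tau_{a+b}$. If $f\in F_s$ and $g\in F_t$, then $fg\in F_{s+t}$ and $\tau_a(fg)=\tau_af\cdot\tau_ag$.

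\head{1. Preliminaries}

The Bargmann transform identifies $L^2(\RR^n)$ with $F_1$. It takes the Gaussian multiplied by a polynomial of degree $d$ to a polynomial of degree $d$. It takes the time-frequency shift by $(x,\xi)$ to a unimodular multiple of $\tau_{x-i\xi}$. We identify $(x,\xi)$ with $x-i\xi$, and put
$$\GG(P,\Gamma)=\{\tau_\gamma P\}_{\gamma\in\Gamma}\subset F_1 .$$
Thus $\GG(1,\Gamma)$ is the Gaussian Gabor system. It is a frame when $\Gamma$ is a set of sampling, and a Riesz sequence when $\Gamma$ is a set of interpolation. The two properties are related by the duality theorem of Gabor analysis. A proof for general lattices is given in \cite{GK}.

\stat{Theorem 1.1 (Duality).}{\it Let $P$ be a nonzero polynomial. Then $\GG(P,\Gamma)$ is a frame of $F_1$ if and only if $\GG(P,\Gamma^\circ)$ is a Riesz sequence.}

\medskip
By a {\it valuation} we mean $v=c\cdot\ord_E$, where $c>0$ and $E$ is a prime divisor on a smooth modification $\mu:Y\to X$. Its {\it centre} is $\mu(E)$, and its log discrepancy is $A(v)=c(1+\ord_EK_{Y/X})$. We call $v$ {\it normalized} if $A(v)=1$. For $\alpha\geq0$ let
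$$\fq_\alpha(v)=\mu_*\OO_Y(-\lceil\alpha/c\rceil E).$$
An ideal $\fa$ is contained in $\fq_\alpha(v)$ exactly when $v(\fa)\geq\alpha$.

Let $\fa=\prod\fa_i^{c_i}$ be a formal product of ideals with real exponents $c_i\geq0$. Its multiplier ideal $\JJ(\fa)$ consists of the germs $f$ for which $|f|^2\prod|\fa_i|^{-2c_i}$ is locally integrable. We need three standard facts, see \cite{D}.

\smallskip
(a) $V(\JJ(\fa))$ is the union of the centres of the valuations with $v(\fa)\geq A(v)$. Finitely many of them, given by divisors on one log resolution, suffice.

(b) $v(\JJ(\fa))\geq v(\fa)-A(v)$ for every $v$.

(c) If $\fa$ is an ideal, then $v(\fa)\leq A(v)\max_{x\in X}\ord_x\fa$.

\stat{Lemma 1.2.}{\it Let $\fa_1,\dots,\fa_r$ be ideals and $\alpha_1,\dots,\alpha_r$ positive rational numbers. Choose $N>0$ such that all $N/\alpha_i$ are integers, and put $\fc=\sum\fa_i^{N/\alpha_i}$. An irreducible analytic set $Z$ lies in $V(\JJ(\fc^{1/N}))$ if and only if it lies in the centre of a normalized valuation with $v(\fa_i)\geq\alpha_i$ for all $i$.}

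\pf These inequalities say that $v(\fc)\geq N$. Now apply (a).\pfend

The first part of the next theorem is due to Demailly and Koll\'ar \cite{DK}. The second is due to Takagi \cite{T} for two ideals, and to Jow and Miller \cite{JM} in general.

\stat{Theorem 1.3.}{\it (i) For a plurisubharmonic function $\psi\not\equiv-\infty$ near $0\in\CC^n$, let $c_0(\psi)$ be the supremum of the $c$ such that $e^{-c\psi}$ is integrable near $0$. If $\psi_j\to\psi$ in $L^1_{\rm loc}$, then $c_0(\psi)\leq\liminf c_0(\psi_j)$.

(ii) For nonzero ideal sheaves $\fa_i$ on a smooth complex algebraic variety and $c>0$,}
$$\JJ((\fa_1+\dots+\fa_r)^c)=\sum_{c_1+\dots+c_r=c}\JJ(\fa_1^{c_1}\cdots\fa_r^{c_r}).$$

Part (ii) allows one to average two valuations whose centres meet.

\stat{Lemma 1.4.}{\it Let $v,w$ be normalized valuations whose centres contain an irreducible analytic set $Z$. Let $\fa_1,\dots,\fa_r$ be ideals and $0<\theta<1$. Then there is a normalized valuation $u$, whose centre contains $Z$, such that}
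$$u(\fa_i)\geq\frac\theta2\,(v(\fa_i)+w(\fa_i))\qquad\text{\it for all }i.$$

\pf Put $a_i=(v(\fa_i)+w(\fa_i))/2$. We discard the ideals with $a_i=0$, and take $u=v$ if none is left. Fix $\theta<\theta'<1$ and rational numbers $\alpha_i\in[\theta a_i,\theta'a_i]$. With the notation of lemma 1.2, it is enough to show that $\JJ(\fc^{1/N})$ is nontrivial at each point $x\in Z$.

Write $v=c\cdot\ord_E$, on a model where $E+K_{Y/X}$ has simple normal crossing support. Take a point of $E$ over $x$, and adapted coordinates there, the first of which defines $E$. For rational $\epsilon>0$, the monomial valuation $v'$ with weights $(c,c\epsilon,\dots,c\epsilon)$ has centre $x$ and satisfies $v'(\fa_i)\geq v(\fa_i)$. If $\epsilon$ is small, then $A(v')<1/\theta'$. Define $w'$ in the same way. For large $l$, the ideals $\fa_i'=\fa_i+\fm_x^l$ have the same orders as the $\fa_i$ under $v'$ and $w'$. They are generated by polynomials in local coordinates at $x$.

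Suppose that $\JJ(\fc^{1/N})$ is trivial at $x$. It stays trivial when the $\fa_i$ are enlarged to the $\fa_i'$. By theorem 1.3 (ii) there are $t_i\geq0$ with sum $1$ such that $\fa=\prod(\fa_i')^{t_i/\alpha_i}$ has trivial multiplier ideal at $x$. By (a),
$$\frac1{\theta'}\leq\sum_i\frac{t_ia_i}{\alpha_i}\leq\frac{v'(\fa)+w'(\fa)}2<\frac{A(v')+A(w')}2<\frac1{\theta'},$$
which is absurd.\pfend

\head{2. Invariant spaces of entire functions}

A closed subspace $U\subset F_t$ is {\it invariant} if $\tau_\lambda U=U$ for all $\lambda\in\Lambda$. Let $\Pi_U$ be the orthogonal projection onto $U$, and put
$$\rho_U(z)=\langle\Pi_Uk_z,k_z\rangle=\sup\{|f(z)|^2\ |\ f\in U,\ \|f\|\leq1\}.$$
Then $\rho_Ue^{-\pi t|z|^2}$ is $\Lambda$-periodic, and $\log\rho_U$ is plurisubharmonic if $U\neq0$. Define
$$\diml U=\int_X\rho_U\,e^{-\pi t|z|^2}dV .$$
In particular $\diml F_t=t^n|\Lambda|$.

This is the von Neumann dimension over the twisted group algebra of $\Lambda$, see \cite{A}, \cite{B}. Indeed $L^2(\CC^n,e^{-\pi t|z|^2}dV)$ is a multiple of the twisted regular representation $\ell^2(\Lambda)$. For a closed invariant subspace of $\ell^2(\Lambda)$ itself, the dimension is the common value of the diagonal entries of the orthogonal projection. We use two standard properties of $\diml$ on spaces of finite dimension. It is continuous along decreasing sequences. For a bounded equivariant operator, the dimension of the source is the sum of the dimensions of the kernel and of the closure of the image.

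For an ideal $\fa$, let $F_t(\fa)$ be the invariant subspace of those $f\in F_t$ which are sections of $\fa$, and put
$$h_t(\fa)=\diml F_t(\fa).$$
For any $a\in\CC^n$, the operator $\tau_a$ takes $F_t(\fa)$ to the space attached to the translate of $\fa$ by $a$. Hence {\it $h_t(\fa)$ does not change when $\fa$ is translated.}

In the other direction, the elements of a nonzero invariant subspace $U$ generate a periodic coherent ideal sheaf on $\CC^n$. This defines an ideal $\fb(U)$ on $X$, the {\it base ideal} of $U$.

\stat{Lemma 2.1.}{\it (i) Let $T\neq0$ be an operator on $F_t$ which commutes with the $\tau_\lambda$ and satisfies $0\leq T\leq1$. Let $U$ be the closure of its image. Then $\langle Tk_z,k_z\rangle\leq\rho_U(z)$, and both functions are locally comparable to $|\fb(U)|^2$.

(ii) There is a constant $C_0$, depending only on $\Lambda$, such that $F_t(\fq_\alpha(v))=0$ whenever $\alpha>C_0tA(v)$.}

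\pf (i) The inequality holds because $T\leq\Pi_U$. If $(e_i)$ is an orthonormal basis of $F_t$, then $\langle Tk_z,k_z\rangle=\sum|(T^{1/2}e_i)(z)|^2$. The functions $T^{1/2}e_i$ span a dense subspace of $U$. They generate $\fb(U)$, since the sections of a coherent ideal sheaf are closed under locally uniform limits. Locally finitely many of them suffice, and this gives the lower bound.

For the upper bound, pass to a log resolution of $\fb(U)$. In a polydisc on it, the ideal is generated by a monomial $g$. The functions $f/g$, for $f$ in the unit ball of $U$, are holomorphic. They are uniformly bounded on the distinguished boundary, and hence on the polydisc.

(ii) Let $U\neq0$ be invariant, and let $M$ be the maximum of the periodic function $\log\rho_U-\pi t|z|^2$. Fix a bounded fundamental domain, and let $R$ exceed its diameter. For $x$ in this domain, the supremum of $\log\rho_U$ over the ball $B(x,r)$ is a convex function of $\log r$. It is at least $M$ for $r=R$, and at most $M+\pi t(|x|+2R)^2$ for $r=2R$. Its slope at $-\infty$ is $2\ord_x\fb(U)$, by (i). So $\ord_x\fb(U)\leq C_0t$. Now apply (c) to the base ideal of $F_t(\fq_\alpha(v))$, if this space is nonzero.\pfend

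For linear series on a projective variety, the next statement would follow by multiplying by a general section. Here multiplication by a single function is not equivariant, so we average over a basis.

\stat{Proposition 2.2.}{\it Let $\fa\subset\fb$ be ideals. Then $h_t(\fb)-h_t(\fa)$ is a nondecreasing function of $t$. If $\fb/\fa$ has finite length, then $h_t(\fb)-h_t(\fa)$ is at most this length.}

\pf Assume first that $\fb/\fa$ has length one. After a translation it is supported at $0$. Let $\ell$ be a linear form on the stalk $\fb_0$ with kernel $\fa_0$. Then $\ell(gf)=g(0)\ell(f)$, and by the Artin--Rees lemma $\ell$ depends only on a finite jet. So
$${\rm ev}_t:F_t(\fb)\to\ell^2(\Lambda),\qquad f\mapsto(\ell(\tau_{-\lambda}f))_\lambda,$$
is bounded. It is equivariant for the twisted regular representation, and its kernel is $F_t(\fa)$. Let $\Pi_t$ be the projection onto the closure of its image. The diagonal entries of $\Pi_t$ equal $h_t(\fb)-h_t(\fa)$, which is therefore at most $1$.

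Let $s<t$, and let $(g_i)$ be an orthonormal basis of $F_{t-s}$. Let $D_i$ be the diagonal operator on $\ell^2(\Lambda)$ with entries $(t-s)^{-n/2}(\tau_{-\lambda}g_i)(0)$. The formula for the reproducing kernel gives $\sum D_iD_i^*=1$. Moreover
$${\rm ev}_t(g_if)=(t-s)^{n/2}D_i\,{\rm ev}_s(f)\qquad\text{for }f\in F_s(\fb).$$
Hence $T=\sum D_i\Pi_sD_i^*$ satisfies $0\leq T\leq1$, and its image lies in that of $\Pi_t$. It follows that $T\leq\Pi_t$. As $T$ and $\Pi_s$ have the same diagonal, the proposition holds for length one. Summing along a composition series gives the case of finite length.

In general, fix $s<t$. For each $x\in X$, the condition that the germs of $f$ at the points over $x$ lie in $\fa$ is closed. Since $F_s$ and $F_t$ are separable, the conditions at countably many points $x_1,x_2,\dots$ cut out both $F_s(\fa)$ and $F_t(\fa)$. Put $\fc_i=\fa+(\fm_{x_1}\cdots\fm_{x_i})^i\fb$. This has finite colength in $\fb$. By Krull's intersection theorem the spaces $F_t(\fc_i)$ decrease to $F_t(\fa)$, and likewise for $s$. Apply the case already proved to $\fc_i\subset\fb$, and let $i\to\infty$.\pfend

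\stat{Remark 2.3.} Suppose that $\im\langle\,,\rangle$ is integral on $\Lambda$, and let $L$ be a corresponding ample line bundle. For integral $t$, the space $F_t$ is the space of square integrable sections of the Fourier--Mukai transform of $L^t$. The number $h_t(\fa)$ is then $h^0(L^t\otimes\fa\otimes M)$ for general $M\in{\rm Pic}^0(X)$. So $h_t$ extends to arbitrary lattices a cohomological rank function in the sense of \cite{JP}. We will not use this interpretation.

\head{3. Extremal subvarieties of complex tori}

In this section we fix an integer $m\geq1$. For a valuation $v$ put
$$H(v)=\int_0^\infty h_m(\fq_\alpha(v))\,d\alpha,\qquad\sigma=\sup_v\frac{H(v)}{A(v)} .$$
One should think of $H(v)$ as the sum of the orders along $v$ of an adapted basis of $F_m$. It is homogeneous in $v$ and invariant under translations of $X$. By lemma 2.1 (ii), $\sigma$ is finite.

We will compare $v=c\cdot\ord_E$ with other valuations by means of its graded pieces. For integers $k\geq0$ and $1\leq j\leq m$, and for an ideal $\fb$, put
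$$\fa_k=\fq_{ck}(v),\qquad r_{j,k}(\fb)=h_j(\fb\cap\fa_k)-h_j(\fb\cap\fa_{k+1}),$$
and let $r_{0,k}=0$. Thus $r_{j,k}(\fb)$ is the dimension of the closure of the image of $F_j(\fb\cap\fa_k)$ in $F_j/F_j(\fa_{k+1})$. It depends only on the space $F_j(\fb\cap\fa_k)$, and grows with it. It is nondecreasing in $j$ by proposition 2.2, and it vanishes for $ck>C_0mA(v)$. Finally $\sum_kr_{j,k}(\fb)=h_j(\fb)$. Therefore, for every valuation $u$,
\begin{equation}
H(v)=\sum_kck\,r_{m,k}(\OO_X),\qquad H(u)=\sum_k\int_0^\infty r_{m,k}(\fq_\alpha(u))\,d\alpha .
\end{equation}

\stat{Lemma 3.1.}{\it Let $v,w$ be normalized valuations whose centres contain an irreducible analytic set $Z$. Let $\fd_1,\fd_2$ be ideals and $0<\theta<1$. Then there is a normalized valuation $u$, whose centre contains $Z$, such that}
$$H(u)\geq\frac\theta2(H(v)+H(w)),\qquad u(\fd_i)\geq\frac\theta2(v(\fd_i)+w(\fd_i)).$$

\pf The ideals $\fa_k\cap\fq_\beta(w)$ with $ck\leq C_0m$ and $0\leq\beta\leq C_0m$ are finite in number. Apply lemma 1.4 to them and to $\fd_1,\fd_2$. For such $k$ and $\beta$, and for $\alpha\leq\theta(ck+\beta)/2$, we get $\fa_k\cap\fq_\beta(w)\subset\fq_\alpha(u)$. Hence
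$$r_{m,k}(\fq_\alpha(u))\geq r_{m,k}(\fq_\beta(w)).$$
For larger $k$ or $\beta$ the right hand side is zero. Take $\beta=0$ when $\alpha\leq\theta ck/2$, and $\beta=2\alpha/\theta-ck$ otherwise. This gives
$$\int_0^\infty r_{m,k}(\fq_\alpha(u))\,d\alpha\geq\frac\theta2\Big(ck\,r_{m,k}(\OO_X)+\int_0^\infty r_{m,k}(\fq_\beta(w))\,d\beta\Big).$$
Now sum over $k$ and use (1).\pfend

Next we attach to $v$ a product of base ideals. Each part of a graded piece is counted at the first level $j$ at which it appears. This choice is what leads to the constant $n^n$, rather than $(n+1)^n$, in section 4. Put
$$p_{j,k}=r_{j,k}(\OO_X)-r_{j-1,k}(\OO_X)\geq0\qquad(1\leq j\leq m).$$
Only finitely many $p_{j,k}$ are nonzero, and
\begin{equation}
\sum_kp_{j,k}=(j^n-(j-1)^n)|\Lambda| .
\end{equation}
From now on, sums and products over $(j,k)$ run over the pairs with $p_{j,k}>0$. For these pairs the space $U_{j,k}=F_j(\fa_k)$ is nonzero. Define
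$$\fb_v=\prod_{j,k}\fb(U_{j,k})^{p_{j,k}} .$$

\stat{Lemma 3.2.}{\it We have $v(\fb_v)\geq H(v)$, and $w(\fb_v)\leq H(w)$ for every valuation $w$.}

\pf The first inequality follows from (1), because $v(\fb(U_{j,k}))\geq ck$ and $\sum_jp_{j,k}=r_{m,k}(\OO_X)$.

For the second, fix $k$ and $\alpha>0$. Let $S$ be the set of those $j$ for which $p_{j,k}>0$ and $w(\fb(U_{j,k}))\geq\alpha$. If $S$ is not empty, let $i$ be its largest element. Then $F_i(\fa_k)=F_i(\fa_k\cap\fq_\alpha(w))$, and so
$$\sum_{j\in S}p_{j,k}\leq r_{i,k}(\OO_X)=r_{i,k}(\fq_\alpha(w))\leq r_{m,k}(\fq_\alpha(w)).$$
The outer inequality is trivial if $S$ is empty. Integrate it over $\alpha$, sum over $k$, and use (1).\pfend

We say that an irreducible analytic set $Z\neq X$ is {\it extremal} if there is a number $\kappa>0$ with the following property. For every $\eta>0$ there is a normalized valuation $v$ with centre $Z$ such that
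$$H(v)\geq\sigma-\eta\qquad\text{and}\qquad v(I_Z)\geq\kappa .$$
It is essential that $\kappa$ does not depend on $\eta$. Translates of extremal sets are extremal.

\stat{Proposition 3.3.}{\it If $\sigma>0$, then some subtorus $B\neq X$, possibly $B=\{0\}$, is extremal.}

\pf The main step is the following.

\stat{Claim 3.4.}{\it There exists an extremal set.}

\medskip
\noindent{\it Proof of claim 3.4.} Choose normalized valuations $v_j$ with $H(v_j)\to\sigma$. After translating them, we may assume that their centres contain $0$. For rational $\alpha>0$, let $\Pi_{j,\alpha}$ be the projection onto $F_m(\fq_\alpha(v_j))$. Passing to a subsequence, we may assume that for each $\alpha$ the $\Pi_{j,\alpha}$ converge weakly to an operator $T_\alpha$. Then $0\leq T_\alpha\leq1$, and $T_\alpha$ commutes with the $\tau_\lambda$. The functions $\rho_{j,\alpha}(z)=\langle\Pi_{j,\alpha}k_z,k_z\rangle$ are locally equicontinuous, so they converge locally uniformly to $\rho_\alpha(z)=\langle T_\alpha k_z,k_z\rangle$. Let $U_\alpha$ be the closure of the image of $T_\alpha$. Then
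$$d(\alpha):=\lim_jh_m(\fq_\alpha(v_j))=\int_X\rho_\alpha e^{-\pi m|z|^2}dV\leq\diml U_\alpha .$$
For an integer $l\geq1$, let $S_l$ be the set of positive $\alpha\in\frac1l\ZZ$ with $d(\alpha)>0$. It is finite by lemma 2.1 (ii). Estimating $H(v_j)$ by an upper Riemann sum and letting $j\to\infty$, we find
\begin{equation}
\frac1l\sum_{\alpha\in S_l}d(\alpha)\geq\sigma-\frac{m^n|\Lambda|}l .
\end{equation}
We only consider large $l$, so that $S_l$ is not empty. Write $\fb_\alpha=\fb(U_\alpha)$ when $d(\alpha)>0$.

Consider the plurisubharmonic functions
$$\psi_j=\max_{\alpha\in S_l}\frac1\alpha\log\rho_{j,\alpha},\qquad\psi=\max_{\alpha\in S_l}\frac1\alpha\log\rho_\alpha .$$
The $\psi_j$ are locally uniformly bounded above and converge pointwise to $\psi\not\equiv-\infty$. Hence they converge in $L^1_{\rm loc}$. Lemmas 1.2 and 2.1 (i), applied to $v_j$, show that $e^{-\psi_j}$ is not integrable near $0$. By theorem 1.3 (i), $c_0(\psi)\leq1$. By lemma 2.1 (i), $e^\psi$ is locally comparable to $\max|\fb_\alpha|^{2/\alpha}$. For such a function integrability is an open condition on the exponent, by (a), so $e^{-\psi}$ is not integrable near $0$ either. Lemma 1.2 now gives a normalized valuation $w_l$ with
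$$w_l(\fb_\alpha)\geq\alpha\qquad\text{for all }\alpha\in S_l .$$

For each ideal $\fa$, the sequence $w_{i!}(\fa)$ is bounded, by (c). Let $\nu(\fa)$ be its limit along a fixed nonprincipal ultrafilter. Then
$$\nu(\fa\fb)=\nu(\fa)+\nu(\fb),\qquad\nu(\fa+\fb)=\min(\nu(\fa),\nu(\fb)),$$
and $\nu(\fb_\alpha)\geq\alpha$ whenever $d(\alpha)>0$. By the Nullstellensatz and the compactness of $X$, $\nu(\fa)>0$ implies $\nu(I_{V(\fa)})>0$. So there is a proper analytic set $Z$ which is minimal subject to $\nu(I_Z)>0$. The product rule shows that $Z$ is irreducible. The rule for sums, applied to $\fa+I_Z$, shows that
\begin{equation}
\nu(\fa)>0\quad\Longrightarrow\quad Z\subset V(\fa).
\end{equation}

Fix a rational number $\kappa$ with $0<2\kappa\leq\nu(I_Z)$. Let $\theta\in(1/2,1)$ be rational. Form $\fc$ and $N$ as in lemma 1.2 from the pairs $(\fb_\alpha,\theta\alpha)$, $\alpha\in S_l$, and the pair $(I_Z,\kappa)$. Then $\nu(\fc)\geq N/\theta$, and (b) gives
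$$\nu(\JJ(\fc^{1/N}))\geq\frac1\theta-1>0 .$$
By (4) and lemma 1.2, there is a normalized valuation $v$, whose centre contains $Z$, with $v(I_Z)\geq\kappa$ and $v(\fb_\alpha)\geq\theta\alpha$ for $\alpha\in S_l$. The first inequality shows that the centre equals $Z$. The second shows that $U_\alpha\subset F_m(\fq_{\theta\alpha}(v))$, so $h_m(\fq_{\theta\alpha}(v))\geq d(\alpha)$. A lower Riemann sum and (3) give
$$H(v)\geq\theta\Big(\sigma-\frac{m^n|\Lambda|}l\Big).$$
Neither $Z$ nor $\kappa$ depends on $\theta$ or $l$, so $Z$ is extremal.\pfend

We return to the proposition. Let $B$ be an extremal set of least dimension, translated so that $0\in B$, and let $\kappa$ be its constant. Let $x\in B$. Write $B\cap(B-x)=Z\cup Z'$, where $Z$ is an irreducible component containing $0$ and $Z'$ is the union of the other components. Choose $N$ with $(I_ZI_{Z'})^N\subset I_B+I_{B-x}$.

Given $\eta>0$, take $v$ as in the definition of extremality of $B$, and let $w$ be its translate with centre $B-x$. For $1/2<\theta<1$, lemma 3.1 gives a normalized valuation $u$, whose centre contains $Z$, such that
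$$H(u)\geq\theta(\sigma-\eta),\qquad u(I_B+I_{B-x})\geq\kappa/4 .$$
The centre of $u$ is irreducible and lies in $B\cap(B-x)$, so it equals $Z$. Hence $u(I_{Z'})=0$ and $u(I_Z)\geq\kappa/(4N)$. Thus $Z$ is extremal. By the choice of $B$, we have $Z=B=B-x$. As this holds for all $x\in B$, the irreducible analytic set $B$ is a subgroup of $X$, that is, a subtorus.\pfend

\head{4. Interpolation and frames}

We first construct the singular weight.

\stat{Proposition 4.1.}{\it Suppose that $|\Lambda|>n^n/n!$. Then there are a $\Lambda$-subspace $W\neq\CC^n$, a number $s<1$, and a $\Lambda$-periodic function $\varphi$, bounded above, such that

i) $\varphi+\pi s|z|^2$ is plurisubharmonic, and

ii) the set of points near which $e^{-\varphi}$ is not integrable is $\Lambda+W$.}

\pf Put $R=(n!|\Lambda|)^{1/n}$, so that $R>n$. By proposition 2.2,
$$h_m(\fm_0^k)\geq m^n|\Lambda|-\binom{n+k-1}n .$$
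Summing over $1\leq k\leq mR$, we find that as $m\to\infty$,
$$\frac{H(\ord_0)}{m^{n+1}}\geq\int_0^R\Big(|\Lambda|-\frac{y^n}{n!}\Big)dy+o(1)=\frac n{n+1}R|\Lambda|+o(1).$$
On the other hand,
$$\gamma:=|\Lambda|\sum_{j=1}^mj\,(j^n-(j-1)^n)=m^{n+1}\Big(\frac n{n+1}|\Lambda|+o(1)\Big).$$
Since $A(\ord_0)=n<R$, we can fix $m$ so large that $\sigma>\gamma$.

Let $B=W/(\Lambda\cap W)$ be the extremal subtorus of proposition 3.3, and let $\kappa$ be its constant. Write $z'=\pr_{W^\perp}z$. The projection $\Lambda'$ of $\Lambda$ is a lattice in $W^\perp$. Choose a $\Lambda'$-periodic function $\psi(z')$ which equals $\log|z'|^2$ near $0$ and is smooth outside $\Lambda'$. Then $\psi+\pi C_1|z|^2$ is plurisubharmonic for some $C_1>0$.

Choose $\epsilon>0$ so that $s=\gamma/\sigma+\epsilon C_1$ is less than $1$. Then choose $0<\theta<1$ and $\eta>0$ so that
$$\theta(1-\eta/\sigma)+\epsilon\kappa\geq1 .$$
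Let $v$ be a normalized valuation with centre $B$, $H(v)\geq\sigma-\eta$ and $v(I_B)\geq\kappa$. With the numbers $p_{j,k}$ and the spaces $U_{j,k}$ attached to $v$, put
$$\varphi=\frac\theta\sigma\sum_{j,k}p_{j,k}\big(\log\rho_{U_{j,k}}-\pi j|z|^2\big)+\epsilon\psi .$$
This function is periodic and bounded above. By (2), $\sum jp_{j,k}=\gamma$, which gives i).

By lemma 2.1 (i), $e^{-\varphi}$ fails to be locally integrable exactly over $V(\JJ(\fa))$, where $\fa=\fb_v^{\theta/\sigma}I_B^\epsilon$. If the centre of a valuation $w$ is not contained in $B$, then lemma 3.2 gives
$$w(\fa)\leq\frac\theta\sigma H(w)\leq\theta A(w)<A(w).$$
For $v$ itself the same lemma gives
$$v(\fa)\geq\frac\theta\sigma(\sigma-\eta)+\epsilon\kappa\geq1=A(v).$$
By (a), $V(\JJ(\fa))=B$, which is ii).\pfend

\stat{Theorem 4.2.}{\it Suppose that every nonzero $\Lambda$-subspace $W$ satisfies
$$|\Lambda\cap W|>\frac{b^b}{b!},\qquad b=\dim W .$$
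Then there are $t<1$ and $f\in F_t$ such that $f(0)=1$ and $f(\lambda)=0$ for all nonzero $\lambda\in\Lambda$.}

\pf We use induction on $n$. Take $W$, $s$ and $\varphi$ from proposition 4.1, and write $z=(z',z'')\in W^\perp\oplus W$. The lattice $\Lambda\cap W$ in $W$ satisfies the hypothesis of the theorem. So for some $t'<1$ there is an entire function $g$ on $W$ with $|g|^2\leq Ce^{\pi t'|z''|^2}$, which equals $1$ at $0$ and vanishes at the other points of $\Lambda\cap W$. If $W=0$ we take $g=1$ and $t'=0$. Fix $t$ with $\max(s,t')<t<1$.

Let $\chi$ be a smooth function on $W^\perp$, equal to $1$ near $0$, whose support is compact and contains no other point of $\pr_{W^\perp}\Lambda$. The form
$$\omega=\bar\partial\big(\chi(z')g(z'')\big)$$
is supported at positive distance from $\Lambda+W$. By ii) and periodicity, the integrals of $e^{-\varphi}$ over the intersections of this support with unit cubes are uniformly bounded. On the support $z'$ is bounded, and $|\omega|^2e^{-\pi t|z|^2}\leq C'e^{-\pi(t-t')|z''|^2}$. Therefore
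$$\int|\omega|^2e^{-\varphi-\pi t|z|^2}dV<\infty .$$
The weight $\varphi+\pi t|z|^2$ is the sum of a plurisubharmonic function and $\pi(t-s)|z|^2$. H\"ormander's $L^2$ estimate \cite{D} gives a solution of $\bar\partial u=\omega$ with
$$\int|u|^2e^{-\varphi-\pi t|z|^2}dV<\infty .$$
The function $u$ is holomorphic near $\Lambda+W$, so by ii) it vanishes on $\Lambda+W$. As $\varphi$ is bounded above, $f=\chi g-u$ belongs to $F_t$. It equals $g$ on $W$, and it vanishes on the other components of $\Lambda+W$.\pfend

\stat{Theorem 4.3.}{\it Let $\Gamma\subset\CC^n$ be any lattice of rank $2n$, and let $P$ be a nonzero polynomial of degree $d$. Suppose that
$$|\pr_W\Gamma|<\frac{b!}{((d+1)b)^b},\qquad b=\dim W,$$
for every nonzero complex subspace $W$ such that $\pr_W\Gamma$ is discrete. Then $\GG(P,\Gamma)$ is a frame of $F_1$, and $\GG(P,\Gamma^\circ)$ is a Riesz sequence.}

\pf Let $\Lambda=\Gamma^\circ$. For a complex subspace $W$, the group $\Lambda\cap W$ is $i$ times the euclidean dual of $\pr_W\Gamma$ in $W$. So $W$ is a $\Lambda$-subspace exactly when $\pr_W\Gamma$ is discrete, and then
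\begin{equation}
|\Lambda\cap W|\cdot|\pr_W\Gamma|=1 .
\end{equation}
Hence theorem 4.2 applies to $(d+1)^{-1/2}\Lambda$. Rescaling, we obtain $f\in F_t$, with $t<1/(d+1)$, which equals $1$ at $0$ and vanishes on the rest of $\Lambda$.

Choose a polynomial $Q$ such that $G=Qf^{d+1}$ is congruent to $P$ modulo $\fm_0^{d+1}$. Then $|G|^2e^{-\pi|z|^2}\leq Ce^{-c|z|^2}$ for some $c>0$. Monomials are orthogonal in $F_1$, so $\langle G,P\rangle=\|P\|^2$. For nonzero $\lambda\in\Lambda$, the function $\tau_\lambda G$ vanishes to order at least $d+1$ at $0$, so it is orthogonal to $P$. Thus the systems $\{\tau_\lambda P\}$ and $\{\tau_\lambda G/\|P\|^2\}$ are biorthogonal. The Gram matrix of each has Gaussian decay off the diagonal, so both are Bessel sequences. It follows that $\GG(P,\Lambda)$ is a Riesz sequence, and theorem 1.1 completes the proof.\pfend

\stat{Corollary 4.4.}{\it For a lattice $\Gamma\subset\CC^n$ let
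$$\delta(\Gamma)=\sup_W|\pr_W\Gamma|^{1/\dim W},$$
where $W$ runs over the nonzero complex subspaces such that $\pr_W\Gamma$ is discrete. Let $a>0$.

i) If $a^2\delta(\Gamma)\leq1/e$, then the Gaussian generates a frame over $a\Gamma$.

ii) If $a^2\delta(\Gamma)>1$, then it does not.}

\pf As $\delta(a\Gamma)=a^2\delta(\Gamma)$, we may take $a=1$. Part i) follows from theorem 4.3, because $b!/b^b>e^{-b}$.

Part ii) is the usual density obstruction. If $\GG(1,\Gamma)$ is a frame and $\Lambda=\Gamma^\circ$, then $\GG(1,\Lambda)$ is a Riesz sequence. So is its subfamily indexed by $\Lambda\cap W$, for any nonzero $\Lambda$-subspace $W$. This subfamily has the same Gram matrix when formed in the Fock space of $W$. Hence the evaluation map from that space to $\ell^2(\Lambda\cap W)$ is onto. Comparing von Neumann dimensions gives $|\Lambda\cap W|\geq1$. By (5), $\delta(\Gamma)\leq1$.\pfend

In the range of covolumes considered in \cite{LW}, the possible exceptions are now confined to an explicit nowhere dense set.

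\stat{Corollary 4.5.}{\it Let $n\geq2$, and let $\Gamma_0$ be a lattice with $|\Gamma_0|<n!/n^n$. Near $\Gamma_0$, the lattices over which the Gaussian does not generate a frame lie in a finite union of real analytic submanifolds of codimension at least $2n-2$.}

\pf Parametrize the nearby lattices by $\Gamma^\circ=g\ZZ^{2n}$, with $g$ in a small compact neighbourhood in $GL_{2n}(\RR)$. Suppose that $\GG(1,\Gamma)$ is not a frame. By theorem 4.3 and (5), there is a primitive sublattice $M\subset\ZZ^{2n}$ of rank $2b$, with $0<b<n$, such that $gM$ spans a complex subspace and $|gM|\leq b^b/b!$. The last inequality leaves finitely many $M$, uniformly in $g$. For each of them, $g\mapsto gM\otimes\RR$ is a submersion to the real Grassmannian. In it the complex subspaces form a submanifold of codimension $2b(n-b)\geq2n-2$.\pfend

\stat{Remark 4.6.} Polarizations of type $(1,2,\dots,2)$, whose base points are classical, limit any improvement of the constants. For such a polarization $|\Lambda|=2^{n-1}$. The sections of a symmetric line bundle are the entire functions fixed by the operators $\varepsilon(\lambda)\tau_\lambda$, where $\varepsilon:\Lambda\to\{\pm1\}$ is a semicharacter. On a product of elliptic curves we may choose $\varepsilon$ so that every section is odd: take the odd theta function on the first factor, and the second order theta functions on the others. The dimension of the space of even sections is constant as the complex structure varies in the Siegel space. So all sections are odd on a very general member too, and such a member is simple.

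The series $\sum\varepsilon(\lambda)\tau_\lambda1$ is an even section, hence zero. So the Gram matrix of $\GG(1,\Lambda)$ annihilates the bounded sequence $\varepsilon$. Truncating $\varepsilon$ to large boxes shows that $\GG(1,\Lambda)$ is not a Riesz sequence. Thus there is a lattice $\Gamma$ of covolume $2^{1-n}$, with no discrete projection to a proper nonzero complex subspace, over which the Gaussian does not generate a frame. For $n=1,2$ we have $2^{1-n}=n!/n^n$, so the case $d=0$ of theorem 4.3 is sharp in these dimensions. Letting $n\to\infty$, we see that $e$ cannot be replaced in corollary 4.4 by any number less than $2$.

\stat{Question 4.7.} Does corollary 4.4 hold with $2$ in place of $e$?

\end{document}
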